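# Projectivity of Bridgeland moduli spaces, and stability conditions on projective stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bayer–Macrì class on the moduli space of Bridgeland semistable objects is ample for every numerical stability condition with a mass–Hom bound on a smooth complex projective variety. The same holds for the distinguished stability conditions on any complex projective scheme. In particular these moduli spaces are projective. We also construct stability conditions on every projective Deligne–Mumford stack. For smooth complex stacks their moduli spaces are again projective.

## 1. Introduction

### Previous results

C. Li [Li] proved that every smooth complex projective variety carries a Bridgeland stability condition. Li, Liu, Liu, Macrì, Perry, Stellari and Zhao [L+] constructed a distinguished component $\mathrm{Stab}^\dagger(X)$ for every polarized projective scheme $X$. In characteristic zero they showed that its moduli spaces of semistable objects are proper algebraic spaces.

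Halpern-Leistner and Robotis [HR] obtain proper moduli spaces from a *mass–Hom bound*. They conjecture that this bound holds for every stability condition on a smooth proper category. It holds on $\mathrm{Stab}^\dagger(X)$ by [L+].

These moduli spaces carry the strictly nef class $\ell_\sigma$ of Bayer and Macrì [BM], but they have no known GIT construction in general. Their projectivity is the first open question in [L+, §1.7]; see also [ZL, Remark 1.2]. The known cases include:

- spaces identified with moduli of sheaves or of quiver representations, for instance on $\mathbb P^2$ [ABCH];
- generic stability conditions on K3, abelian and Enriques surfaces [BM, MYY, Nu], and on Kuznetsov components of cubic fourfolds [B+];
- the Uhlenbeck wall on a surface [Ta].

There are also projectivity criteria for spaces with mild singularities [VP].

Another question in [L+, §1.7] asks for stability conditions on Deligne–Mumford stacks. Known cases include quotients by finite groups, by induction [Po, MMS], and certain orbifold surfaces [LR]. Recently Z. Li [ZL] treated smooth projective varieties twisted by a Brauer class.

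### New results

Let $X$ be a projective scheme over $\mathbb C$. Let $\mathcal D$ be $D^b(X)$ or, when $X$ is smooth, any admissible subcategory of $D^b(X)$.

**Theorem A.** *Let $\sigma$ be a numerical stability condition on $\mathcal D$. Assume that either*

*(a) $X$ is smooth and $\sigma$ has a mass–Hom bound, or*

*(b) $\mathcal D=D^b(X)$ and $\sigma\in\mathrm{Stab}^\dagger(X)$.*

*Then for every class $v$ and phase $\phi$, the class $\ell_\sigma$ is ample on the good moduli space $M_\sigma(v,\phi)$ of semistable objects. In particular $M_\sigma(v,\phi)$ is a projective scheme.*

This answers the projectivity question of [L+] over $\mathbb C$. The stability condition need not be generic or rational. Nothing is assumed about $v$ or about the singularities of the moduli space. The theorem covers the tilt stability conditions on all smooth projective surfaces [L+, §1.3] and the twisted stability conditions of [ZL].

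Following Nironi [Ni], a *projective stack* is a tame separated Deligne–Mumford global quotient whose coarse space is a projective scheme. Over $\mathbb C$, every smooth proper Deligne–Mumford stack with projective coarse space is of this kind [Kr].

**Theorem B.** *Let $\mathcal X$ be a projective stack over an algebraically closed field, with a generating sheaf $\mathcal G$ and a very ample line bundle $\mathcal O(1)$ on its coarse space.*

1. *$D^b(\mathcal X)$ has a stability condition $\tau$ with a mass–Hom bound. It has the support property with respect to Nironi's modified Hilbert polynomial $n\mapsto\chi(E\otimes\mathcal G^\vee(n))$.*
2. *If $\mathcal X$ is smooth over $\mathbb C$, then $\tau$ has the support property on the full numerical Grothendieck group. For every stability condition in its connected component, all moduli spaces of semistable objects exist and are projective.*

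We do not treat moduli spaces over bases other than $\mathbb C$, or stacks with non-projective coarse space.

### Method

The key idea of [Ni, §4] is that a comparison functor need not preserve semistability. It is enough to bound the instability it creates, and then to apply an estimate on the target. Nironi does this for $E\mapsto\pi_*(\mathcal G^\vee\otimes E)$, where $\pi$ is the map to the coarse space. He controls the loss by the sheaf $\pi_*\mathcal End(\mathcal G)$ and then applies Langer's bound on sections.

Theorem B uses the same functor and the same sheaf, with phases in place of slopes.

Theorem A follows the same pattern but needs a new estimate. We push a family of semistable objects over a curve $C$ forward to $X$. The result need not be semistable. However, after a suitable twist its mass is at most a constant times $\ell_\sigma\cdot C$, with a constant independent of $C$ (Proposition 3.3). The mass–Hom bound then plays the role of Langer's bound. It gives a lower bound for Seshadri constants of $\ell_\sigma$, and ampleness follows from the Nakai–Moishezon criterion.

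## 2. Conventions and quoted results

Functors are derived, and $\hom=\dim\operatorname{Hom}$. We write $D^{\le n}$ and $D^{\ge n}$ for the standard t-structure.

A stability condition $\sigma=(Z,\mathcal P)$ [Br] is always assumed to have the support property. Thus $Z$ factors through a class map to a finite rank lattice, and $\|[E]\|\le \mathrm{const}\cdot|Z(E)|$ for semistable $E$.

We call $\sigma$ *numerical* if the class map factors through $K_{\rm num}$, the finite rank quotient of $K_0$ by the kernel of the Euler pairing with perfect complexes. Then $Z$ is a finite complex linear combination of functions $\chi(A,-)$ with $A$ perfect.

The *mass* $m(E)$ is the sum of $|Z|$ over the Harder–Narasimhan (HN) factors of $E$. A *mass–Hom bound* means that for each perfect $A$ there is a constant $c_A$ with
$$\hom(A,E)\le c_A\,m(E)\quad\text{for all }E.$$

A *family* over $T$ is a $T$-perfect complex on $X\times T$ whose fibres lie in $\mathcal D$. We use the following results.

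**(Q1)** In both cases of Theorem A, $\sigma$ has a mass–Hom bound. Moreover each stack $\mathcal M_\sigma(v,\phi)$ of semistable objects is algebraic of finite type, with affine diagonal and a proper good moduli space. For (a) see [HR, Theorem 2.35, Remark 2.36, Proposition 2.41]. For (b) see [L+, Theorems 1.1 and 1.3, Remark 1.2] and [B+, Theorem 21.24].

**(Q2)** Such a good moduli map $\mathcal M\to M$ is surjective and universally closed. A line bundle on $\mathcal M$ descends to $M$ if the stabilizers of closed points act trivially on it [Al, Theorems 4.16 and 10.3]. The map satisfies the existence part of the valuative criterion for discrete valuation rings, after a finite extension of the fraction field [AHH, Theorem A.8].

**(Q3)** An $\mathbb R$-line bundle $\ell$ on a proper algebraic space over $\mathbb C$ is ample if $\ell^{\dim W}\cdot W>0$ for every integral closed subspace $W$ of positive dimension [FM, Theorem 1.6]. Here ample means a positive real combination of ample line bundles.

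**(Q4)** Fix a field, an integer $N\ge1$, a finite set $J\subset\mathbb Z$ and $\varepsilon>0$. There is a stability condition on $D^b(\mathbb P^N)$, with support on $K_0(\mathbb P^N)$ and a mass–Hom bound, such that $Z$ takes values in $\mathbb Z[i]$ and
$$|\phi^\pm(B(j))-\phi^\pm(B)|<\varepsilon\qquad(j\in J,\ B\ne0).$$
Here $\phi^\pm$ are the extreme HN phases. These are the large volume stability conditions of [Li, L+], rescaled. The phase estimate is [ZL, Lemma 3.1].

**Lemma 2.1.** *For any slicing $\mathcal P$ of $D^b(X)$, with $X$ projective over a field, there is $c$ with $\mathcal P(0,1]\subset D^{\ge-c}$. If $X=\mathbb P^N$, we may also arrange $\mathcal P(0,1]\subset D^{\le c}$.*

*Proof.* Embed $X$ in $\mathbb P^N$. Let $E\in\mathcal P(0,1]$ and $0\le j\le N$. Comparing phases gives $\operatorname{Hom}(\mathcal O_X(j),E[n])=0$ for $n\ll0$, uniformly in $E$. On $\mathbb P^N$, Serre duality gives the same for $n\gg0$. Now apply Beilinson's resolution of the diagonal. ∎

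## 3. Families over a curve

Let $\sigma$ be as in Theorem A and put $\mathcal A=\mathcal P(0,1]$. Fix a class $w$ with $Z(w)=ih$, where $h>0$. If $E$ lies in $\mathcal P(0,\frac12]$ or in $\mathcal P[\frac12,1]$, the charges of its HN factors lie in one quadrant. Hence
$$m(E)\le|\operatorname{Re}Z(E)|+\operatorname{Im}Z(E).\tag{1}$$

**Lemma 3.1.** *There is $\gamma>0$ with the following property. If $E\in\mathcal P(\frac12)$ is stable of class $w$ and $0\ne K\subsetneq E$ in $\mathcal A$, then $\operatorname{Re}Z(K)\ge\gamma$.*

*Proof.* We have $K\in\mathcal P(0,\frac12]$ and $E/K\in\mathcal P[\frac12,1]$, so $\operatorname{Re}Z(K)\ge0$. Equality would put both objects in $\mathcal P(\frac12)$, contradicting stability.

If $\operatorname{Re}Z(K)\le1$, then $m(K)\le1+h$ by (1). By the support property, such $K$ have only finitely many classes. ∎

Let $C$ be a smooth connected projective curve. Let $\mathcal E$ be a family over $C$ of semistable objects of class $w$ and phase $\frac12$. Write $p,q$ for the projections of $X\times C$ to $X$ and $C$, and set
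$$\Phi(L)=p_*(\mathcal E\otimes q^*L).$$

**Lemma 3.2.** *Let $T\in D^b(X)$.*

*(a) Suppose $\operatorname{Hom}(T,\mathcal E_c[n])=0$ for all $c\in C$ and $n<0$. Then there is a vector bundle $R$ on $C$ such that*
$$\operatorname{Hom}(T,\Phi(L))=H^0(C,R\otimes L)$$
*for all line bundles $L$, and $\operatorname{rk}R\le\hom(T,\mathcal E_c)$ for all $c$.*

*(b) Suppose $\operatorname{Hom}(\mathcal E_c,T[n])=0$ for all $c\in C$ and $n<0$. Then there is a vector bundle $R'$ on $C$ such that*
$$\operatorname{Hom}(\Phi(L)[1],T)=H^0(C,R'\otimes L^{-1})$$
*for all line bundles $L$, and $\operatorname{rk}R'\le\hom(\mathcal E_c,T)$ for all $c$.*

*Proof.* (a) The complex $\mathcal K=q_*R\mathcal Hom(p^*T,\mathcal E)$ is bounded below with coherent cohomology. Its derived fibre at $c$ is $R\operatorname{Hom}(T,\mathcal E_c)$. Since $C$ is a smooth curve, there are exact sequences
$$0\to\mathcal H^n(\mathcal K)\otimes k(c)\to\operatorname{Hom}(T,\mathcal E_c[n])\to\operatorname{Tor}_1(\mathcal H^{n+1}(\mathcal K),k(c))\to0,$$
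where the tensor product is underived. So $\mathcal H^n(\mathcal K)=0$ for $n<0$, and $R=\mathcal H^0(\mathcal K)$ is torsion free with the stated rank bound. Finally, $R\operatorname{Hom}(T,\Phi(L))=R\Gamma(C,\mathcal K\otimes L)$.

(b) Apply the same argument to $\mathcal K'=q_*R\mathcal Hom(\mathcal E,p^*T)\otimes\omega_C$. Duality for $p$ gives $R\operatorname{Hom}(\Phi(L)[1],T)=R\Gamma(C,\mathcal K'\otimes L^{-1})$. ∎

Taking $T\in{}^\perp\mathcal D$ in (a) shows that $\Phi(L)\in\mathcal D$. Taking $T\in\mathcal P(>\frac12)$ in (a) and $T\in\mathcal P(<\frac12)$ in (b) shows that $\Phi(L)\in\mathcal P[-\frac12,\frac12]$. Thus $\Phi(L)$ has at most two nonzero cohomology objects with respect to $\mathcal A$:
$$\Phi^0(L)\in\mathcal P(0,\tfrac12],\qquad \Phi^1(L)\in\mathcal P[\tfrac12,1].$$

For each $c\in C$ there is an exact sequence in $\mathcal A$
$$0\to\Phi^0(L)\to\Phi^0(L(c))\to\mathcal E_c\to\Phi^1(L)\to\Phi^1(L(c))\to0.\tag{2}$$
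Hence $Z(\Phi(L))=Z(\Phi(\mathcal O_C))+ih\deg L$. In particular the number
$$\delta=\delta(\mathcal E):=\operatorname{Re}Z(\Phi(L))$$
does not depend on $L$. Since $\operatorname{Re}Z(\Phi^1(L))\le0$, we have
$$0\le\operatorname{Re}Z(\Phi^0(L))\le\delta.\tag{3}$$
This recovers the inequality $\delta\ge0$ of [BM]. The next proposition is the main estimate.

**Proposition 3.3.** *Suppose that $\mathcal E_c$ is stable for all $c$ in a nonempty open subset $C^\circ\subset C$. Then there is a line bundle $L$ such that $Q=\Phi(L)[1]$ lies in $\mathcal A$ and*
$$m(Q)\le(1+h/\gamma)\,\delta .$$

*Proof.* Let $K(L,c)\subset\mathcal E_c$ be the image of $\Phi^0(L(c))$ in (2). If $D$ is an effective divisor not containing $c$, the inclusion $L\subset L(D)$ is an isomorphism near $c$. Therefore
$$K(L,c)\subset K(L(D),c).\tag{4}$$

For $c\in C^\circ$, call the step $L\subset L(c)$ *empty* if $K(L,c)=0$, *full* if $K(L,c)=\mathcal E_c$, and *partial* otherwise. Empty and full steps leave $\operatorname{Re}Z(\Phi^0)$ unchanged. A partial step raises it by at least $\gamma$. By (3):

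> $(*)$ Any chain of steps contains at most $\delta/\gamma$ partial steps.

*Step 1: vanishing.* Let $c_1,c_2,\ldots\in C^\circ$ and $D_n=c_1+\dots+c_n$. We claim that for every $L$,
$$\Phi^1(L(D_n))=0\quad\text{and}\quad\Phi^0(L(-D_n))=0\qquad(n\gg0).$$

Along the chain $L(D_n)$, the nonnegative number $\operatorname{Im}Z(\Phi^1)$ never increases, and it drops by $h$ at each empty step. Together with $(*)$, this shows that all but finitely many steps are full. So $\Phi^1(L(D_n))$ is eventually isomorphic to a fixed $T\in\mathcal A$. For large $n$, Lemma 3.2(b) gives
$$\operatorname{Hom}(T,T)=\operatorname{Hom}(\Phi(L(D_n))[1],T)=H^0(C,R'\otimes L^{-1}(-D_n))=0.$$
Hence $T=0$.

Going down the chain $L(-D_n)$, the nonnegative number $\operatorname{Im}Z(\Phi^0)$ never increases, and it drops by $h$ at each full step. So all but finitely many steps are empty, and $\Phi^0(L(-D_n))$ is eventually a fixed $T\in\mathcal A$. By Lemma 3.2(a), $\operatorname{Hom}(T,T)=H^0(C,R\otimes L(-D_n))=0$ for large $n$. This proves the claim.

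*Step 2: two extremal choices.* By Step 1 there are line bundles with $\Phi^0(L)=0$. They satisfy $\operatorname{Im}Z(\Phi(L))\le0$, so their degrees are bounded above. Choose such an $L$ of maximal degree.

By Step 1 again, there is a finite set $\{c_1,\dots,c_k\}$ of distinct points of $C^\circ$ with $\Phi^1(L(c_1+\dots+c_k))=0$. Choose such a set with $k\ge0$ minimal, and put $D_j=c_1+\dots+c_j$.

*Step 3: all $k$ steps are partial.* By (4),
$$K(L,c_j)\subset K(L(D_{j-1}),c_j)\subset K(L(D_k-c_j),c_j).$$
The left term is $\Phi^0(L(c_j))$, which is nonzero by maximality of $\deg L$. The quotient of $\mathcal E_{c_j}$ by the right term is $\Phi^1(L(D_k-c_j))$, which is nonzero by minimality of $k$. So every step $L(D_{j-1})\subset L(D_j)$ is partial, and $k\le\delta/\gamma$ by $(*)$.

Now $Q=\Phi^1(L)$ lies in $\mathcal P[\frac12,1]$ and $\operatorname{Re}Z(Q)=-\delta$. Since $\Phi(L(D_k))\in\mathcal A$,
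$$\operatorname{Im}Z(Q)=kh-\operatorname{Im}Z(\Phi(L(D_k)))\le kh.$$
By (1), $m(Q)\le\delta+kh\le(1+h/\gamma)\delta$. ∎

**Proposition 3.4.** *Let $S$ be a stable object of class $w$ and phase $\frac12$. There is a constant $\kappa(S)>0$, independent of $C$ and $\mathcal E$, with the following property. Let $\mathcal E$ be as in Proposition 3.3, with $\mathcal E_c\not\cong S$ for some $c\in C^\circ$. Let $B\subset C$ be an effective divisor with $\mathcal E|_{X\times B}\cong S\boxtimes\mathcal O_B$. Then*
$$\deg B\le\kappa(S)\,\delta(\mathcal E).$$

*Proof.* We first find $b>0$ with $\hom(S,Q)\le b\,m(Q)$ for all $Q\in\mathcal A$. If $X$ is smooth, this is the mass–Hom bound. Otherwise $\mathcal D=D^b(X)$, and $\mathcal A\subset D^{\ge-n}$ for some $n$ by Lemma 2.1. Truncating a locally free resolution gives a perfect complex $A$ and a map $A\to S$ with cone in $D^{<-n}$. Then $\operatorname{Hom}(S,Q)$ injects into $\operatorname{Hom}(A,Q)$, and the mass–Hom bound for $A$ gives $b$.

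Take $L$ and $Q$ from Proposition 3.3. The sequence $0\to L\to L(B)\to\mathcal O_B\to0$ gives a triangle
$$\Phi(L(B))\to S^{\oplus\deg B}\to Q .$$
Non-isomorphic stable objects of the same phase have no nonzero maps between them, so $\operatorname{Hom}(S,\mathcal E_c)=0$ for some $c$. By Lemma 3.2(a), $\operatorname{Hom}(S,\Phi(L(B)))=0$. Applying $\operatorname{Hom}(S,-)$ to the triangle gives
$$\deg B\le\hom(S,Q)\le b\,(1+h/\gamma)\,\delta.\qquad∎$$

## 4. Proof of Theorem A

We may assume that there is a nonzero semistable object of class $v$ and phase $\phi$. After rotating and rescaling $\sigma$, we may assume $Z(v)=i$ and $\phi=\frac12$. Write $\mathcal M(w)=\mathcal M_\sigma(w,\frac12)$ and $M=M_\sigma(v,\frac12)$.

**The class $\ell_\sigma$.** Write $\operatorname{Re}Z=\sum_j a_j\chi(A_j,-)$ with $A_j$ perfect and $a_j\in\mathbb R$. After regrouping, we may assume that the $a_j$ are linearly independent over $\mathbb Q$. Then $\chi(A_j,E)=0$ for all $j$ and all $E\in\mathcal P(\frac12)$.

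Let $\lambda_j$ be the determinant line bundle on $\mathcal M(v)$ with fibre $\det R\operatorname{Hom}(A_j,E)$ at $E$. A one-parameter subgroup of $\operatorname{Aut}(E)$ is a decomposition $E=\bigoplus E_n$ in $\mathcal P(\frac12)$. It acts on this fibre with weight $\sum n\,\chi(A_j,E_n)=0$. Since $\operatorname{Aut}(E)$ is a connected linear group, it acts trivially. By (Q2), $\lambda_j$ descends to $M$.

Put $\ell=\sum a_j\lambda_j$. For a family $\mathcal E$ of class $v$ over a curve $C$, Riemann–Roch on $C$ gives
$$\deg_C\ell=\sum_j a_j\,\chi(A_j,\Phi(\mathcal O_C))=\delta(\mathcal E).\tag{5}$$
Thus $\ell$ is the Bayer–Macrì class $\ell_\sigma$.

**Extending families.** Suppose finitely many semistable families are given over a dense open subset of a smooth projective curve. Then their pullbacks to some finite cover extend to semistable families over the whole cover. Indeed, by properness in (Q1) and by (Q2), each family extends at each missing point after a finite field extension. Take a Galois extension containing all these fields, spread out the local extensions, and glue.

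Any map from a smooth projective curve to $M$ lifts generically to $\mathcal M(v)$ after a finite cover. By the above, and since $M$ is separated, it lifts everywhere after a further cover. So $\ell$ is nef by (3) and (5).

Now let $W\subset M$ be an integral closed subspace of dimension $d>0$. By (Q3), it remains to show $\ell^d\cdot W>0$.

**Reduction to stable families.** Consider decompositions $v=v_1+\dots+v_s$ into classes of nonzero objects of $\mathcal P(\frac12)$. There are finitely many, by the support property. Each gives a direct sum map $\prod\mathcal M(v_i)\to M$. Its image is closed, because the source is universally closed over $\mathbb C$ and $M$ is separated.

Choose a decomposition whose image contains $W$, with $s$ maximal. One exists, since $s=1$ works. Let $W^\circ\subset W$ be a dense open subset disjoint from the images of all longer decompositions.

An extension of two objects of $\mathcal P(\frac12)$ has the same image in the moduli space as their direct sum, as one sees by scaling the extension class. So if $(E_1,\dots,E_s)$ maps into $W^\circ$, every $E_i$ is stable.

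The stack $\prod\mathcal M(v_i)$ is of finite type and its image contains $W^\circ$. Hence there is a smooth variety $U$ with a dominant quasi-finite map $U\to W^\circ$ that lifts to this stack. The lift gives families $\mathcal E_1,\dots,\mathcal E_s$ of stable objects over $U$.

After shrinking $U$, Chow's lemma and resolution of singularities give a smooth projective variety $Y\supset U$ and a generically finite extension $g:Y\to W$.

**A Seshadri bound.** Fix $y\in U$. Put $S_i=\mathcal E_{i,y}$ and $\kappa=\max_i\kappa(S_i)$.

Let $\Gamma\subset Y$ be an integral curve through $y$. Choose a smooth connected projective curve $C$ and a finite map $f:C\to\Gamma$, of degree $e$, such that each $f^*\mathcal E_i$ extends from $C^\circ=f^{-1}(U)$ to a semistable family $\mathcal E_i'$ over $C$. The map $C\to M$ defined by $\bigoplus\mathcal E'_i$ agrees with $gf$ on $C^\circ$, hence everywhere. By (5),
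$$e\,(g^*\ell\cdot\Gamma)=\sum_i\delta(\mathcal E_i'),$$
and every summand is nonnegative.

The scheme-theoretic fibre $B=f^{-1}(y)$ has degree $e\operatorname{mult}_y\Gamma$. The map $B\to U$ factors through the reduced point $y$, so $\mathcal E_i'|_{X\times B}\cong S_i\boxtimes\mathcal O_B$ for all $i$.

Since $g$ is quasi-finite on $U$, there are an index $i$ and a point $c\in C^\circ$ with $\mathcal E'_{i,c}\not\cong S_i$. Proposition 3.4 gives $\deg B\le\kappa\,\delta(\mathcal E_i')$. Therefore
$$\operatorname{mult}_y\Gamma\le\kappa\,(g^*\ell\cdot\Gamma).\tag{6}$$

**Conclusion.** Let $\beta:\widetilde Y\to Y$ be the blow-up of $y$, with exceptional divisor $N$. By (6) and the nefness of $\ell$, the class $\beta^*g^*\ell-\kappa^{-1}N$ is nef. Its top self-intersection $(g^*\ell)^d-\kappa^{-d}$ is therefore nonnegative. Hence
$$\ell^d\cdot W=\frac{(g^*\ell)^d}{\deg g}>0 .$$
This proves Theorem A. ∎

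## 5. Proof of Theorem B

We first construct t-structures that are approximately compatible with a central charge, and then correct them. Z. Li [ZL] used this two-step scheme for Azumaya algebras on smooth varieties. The first step extends Polishchuk's induction of t-structures [Po], and the second adapts [Br, §7]. We give complete proofs, working within bounded derived categories.

### 5.1 Nironi's functor

Let $f:\mathcal X\to\mathbb P^N$ be the coarse moduli map followed by the embedding given by $\mathcal O(1)$. Define
$$F(E)=f_*(\mathcal G^\vee\otimes E),\qquad G(B)=\mathcal G\otimes f^*B .$$
Then $G:D^b(\mathbb P^N)\to D^b(\mathcal X)$ is left adjoint to $F$. By tameness, $F$ is exact for the standard t-structures. It kills no nonzero object, because $\mathcal G$ is generating [Ni, Lemma 3.4].

The projection formula gives $FG(B)=B\otimes f_*\mathcal End(\mathcal G)$. Fix a finite resolution of $f_*\mathcal End(\mathcal G)$ by sums of line bundles $\mathcal O(j)$, with $j$ in a finite set $J$. Then $FG(B)$ is an iterated extension of objects $B(j)[n]$ with $j\in J$ and $n\ge0$.

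Put $\varepsilon=\frac1{10}$ and choose $\sigma=(Z,\mathcal P)$ on $\mathbb P^N$ as in (Q4). We obtain the analogue of Nironi's slope estimate:
$$FG(\mathcal P(>t))\subset\mathcal P(>t-\varepsilon)\qquad(t\in\mathbb R).\tag{7}$$
Since $Z$ takes values in $\mathbb Z[i]$, the heart $\mathcal P(s,s+1]$ is noetherian for each $s\in\frac12\mathbb Z$ [AP, Proposition 5.0.1].

### 5.2 Approximate t-structures

Define full subcategories of $D^b(\mathcal X)$ by
$$\mathcal V_t=\{E: FE\in\mathcal P(\le t)\},\qquad \mathcal U_t=\{E:\operatorname{Hom}(E,\mathcal V_t)=0\}.$$

**Lemma 5.1.** *If $FA\in\mathcal P(>t)$, then $A\in\mathcal U_t$.*

*Proof.* Put $A_0=A$ and $A_{n+1}=\operatorname{Cone}(GFA_n\to A_n)$. The counit becomes a split epimorphism after applying $F$, so $FA_{n+1}[-1]$ is a summand of $FGFA_n$. By (7), $FA_n\in\mathcal P(>t+n(1-\varepsilon))$. By Lemma 2.1, the top cohomological degree of $A_n$ tends to $-\infty$.

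Let $E\in\mathcal V_t$. Then $\operatorname{Hom}(GFA_n,E)=\operatorname{Hom}(FA_n,FE)=0$. So $\operatorname{Hom}(A_n,E)\to\operatorname{Hom}(A,E)$ is surjective for every $n$. Its source vanishes for $n\gg0$. ∎

**Proposition 5.2.** *Every $E$ fits in a triangle $E'\to E\to E''$ with $E'\in\mathcal U_t$ and $E''\in\mathcal V_t$. Moreover $F(\mathcal U_t)\subset\mathcal P(>t-\varepsilon)$.*

*Proof.* Put $E_0=E$. Given $E_n$, let $B_n\to FE_n\to R_n$ be the triangle with $B_n\in\mathcal P(>t)$ and $R_n\in\mathcal P(\le t)$. Put $E_{n+1}=\operatorname{Cone}(GB_n\to E_n)$. The map $B_n\to FE_n$ factors through $FGB_n$, so the composite $B_n\to FE_{n+1}$ is zero.

Choose $s\in\frac12\mathbb Z$ with $t-1+\varepsilon\le s\le t-\varepsilon$. Let $H^0$ denote cohomology in the noetherian heart $\mathcal P(s,s+1]$. By (7), $FGB_n\in\mathcal P(>s)$. So the maps $H^0(FE_n)\to H^0(FE_{n+1})$ are surjective, and hence are isomorphisms for $n\gg0$. They kill the subobject $H^0(B_n)$. Thus for $n\gg0$ we have $B_n\in\mathcal P(>s+1)$, and so $FGB_n\in\mathcal P(>t)$.

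For such $n$, let $C_n\in\mathcal P(>t)$ be the cone of the unit $B_n\to FGB_n$. The octahedral axiom gives a triangle $C_n\to R_n\to FE_{n+1}$, whose first map vanishes for phase reasons. Hence
$$FE_{n+1}\cong R_n\oplus C_n[1],\qquad R_{n+1}\cong R_n,\qquad B_{n+1}\cong C_n[1].$$
So for large $n$ we have $FE_n\cong R\oplus B_n$ with $R$ fixed. By (7), $\phi^-(B_{n+1})\ge\phi^-(B_n)+1-\varepsilon$, with the convention $\phi^-(0)=+\infty$.

Choose $a$ with $R\in D^{\ge a}$. By Lemma 2.1, we can choose a large $n$ with $B_n\in D^{<a}$. Let $E''$ be the standard truncation of $E_n$ in degrees $\ge a$. Then $FE''\cong R$, so $E''\in\mathcal V_t$.

The fibre $E'$ of $E\to E''$ is an iterated extension of $GB_0,\dots,GB_{n-1}$ and of an object whose image under $F$ is $B_n$. All of these lie in $\mathcal U_t$, by adjunction and Lemma 5.1. Their images under $F$ lie in $\mathcal P(>t-\varepsilon)$. So $E'\in\mathcal U_t$ and $FE'\in\mathcal P(>t-\varepsilon)$.

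Finally, if $E\in\mathcal U_t$, the map $E\to E''$ is zero. Then $E$ is a summand of $E'$, which gives the last assertion. ∎

Thus the pairs $(\mathcal U_t,\mathcal V_t)$ form a nested family of bounded t-structures, with $\mathcal U_{t+1}=\mathcal U_t[1]$. Put $\mathcal Q(a,b]=\mathcal U_a\cap\mathcal V_b$. Each $\mathcal Q(a,a+1]$ is a heart, and $(\mathcal U_t,\mathcal V_t)$ induces a torsion pair on it for $a\le t\le a+1$. We also have
$$F(\mathcal Q(a,b])\subset\mathcal P(a-\varepsilon,b].\tag{8}$$

### 5.3 Correcting the t-structures

Put $Z'=Z\circ F$, and write $e^{-i\pi\theta}Z'=r_\theta+i\,d_\theta$ with $r_\theta,d_\theta$ real.

**Proposition 5.3.** *There is a slicing $\mathcal P'$ of $D^b(\mathcal X)$, compatible with $Z'$, such that $F(\mathcal P'(\theta))\subset\mathcal P[\theta-\varepsilon,\theta+\varepsilon]$.*

*Proof.* Call a triangle $A\to E\to B$ *$\theta$-thin* if all three terms lie in $\mathcal Q(\theta,\theta+\varepsilon]$. By (8), nonzero objects of this category have $r_\theta>0$ and $|d_\theta|\le r_\theta$. Since $Z'$ takes values in $\mathbb Z[i]$, only finitely many values $Z'(A)$ occur for a fixed $E$.

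Define two subcategories of $\mathcal Q(\theta,\theta+\varepsilon]$:

- $E\in\mathcal T_\theta$ if $d_\theta(B)>0$ for every $\theta$-thin triangle $A\to E\to B$ with $B\ne0$;
- $E\in\mathcal F_\theta$ if $d_\theta(A)\le0$ for every $\theta$-thin triangle $A\to E\to B$.

Write $\mathcal S_1*\mathcal S_2$ for the class of middle terms of triangles with first term in $\mathcal S_1$ and third term in $\mathcal S_2$. Set
$$\mathcal U'_\theta=\mathcal U_{\theta+\varepsilon}*\mathcal T_\theta,\qquad\mathcal V'_\theta=\mathcal F_\theta*\mathcal V_\theta .$$
Then
$$\mathcal U_{\theta+\varepsilon}\subset\mathcal U'_\theta\subset\mathcal U_\theta,\qquad \mathcal V_\theta\subset\mathcal V'_\theta\subset\mathcal V_{\theta+\varepsilon}.\tag{9}$$

*Step 1: $D^b(\mathcal X)=\mathcal U'_\theta*\mathcal V'_\theta$.*

It suffices to show that each $E\in\mathcal Q(\theta,\theta+\varepsilon]$ lies in $\mathcal T_\theta*\mathcal F_\theta$. Choose a thin triangle $A\to E\to B$ with $d_\theta(A)$ maximal and, subject to that, $r_\theta(A)$ minimal.

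Suppose there is a thin triangle $A'\to A\to A''$ with $A''\ne0$ and $d_\theta(A'')\le0$. Then $A'$ would be a better choice than $A$. Suppose there is a thin triangle $B'\to B\to B''$ with $d_\theta(B')>0$. Then the fibre of $E\to B''$ would be a better choice. So $A\in\mathcal T_\theta$ and $B\in\mathcal F_\theta$.

*Step 2: Let $|\theta-\theta_0|\le\varepsilon$ and $\mathcal H=\mathcal Q(\theta_0-\frac12,\theta_0+\frac12]$. In $\mathcal H$, nonzero quotients of objects of $\mathcal U'_\theta\cap\mathcal H$ have $d_\theta>0$, and subobjects of objects of $\mathcal V'_\theta\cap\mathcal H$ have $d_\theta\le0$.*

By (8), $d_\theta>0$ on nonzero objects of the torsion class $\mathcal U_{\theta+\varepsilon}\cap\mathcal H$. Likewise $d_\theta\le0$ on the torsion-free class $\mathcal V_\theta\cap\mathcal H$. Both properties in the claim are preserved by extensions. So it suffices to treat $\mathcal T_\theta$ and $\mathcal F_\theta$.

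Let $E\in\mathcal T_\theta$ and let $E/A$ be a nonzero quotient. Dividing $E/A$ by its $\mathcal U_{\theta+\varepsilon}$-part, we reduce to the case $0\neq E/A\in\mathcal V_{\theta+\varepsilon}$. Let $A'\subset A$ be the $\mathcal U_\theta$-part. Then $A'\to E\to E/A'$ is thin, and
$$0<d_\theta(E/A')=d_\theta(A/A')+d_\theta(E/A)\le d_\theta(E/A).$$

Let $E\in\mathcal F_\theta$ and $A\subset E$. Replacing $A$ by its $\mathcal U_\theta$-part does not decrease $d_\theta(A)$, so assume $A\in\mathcal U_\theta$. Let $A'\subset E$ be the preimage of the $\mathcal U_{\theta+\varepsilon}$-part of $E/A$. Then $A'\to E\to E/A'$ is thin, and $d_\theta(A)\le d_\theta(A')\le0$.

*Step 3: $\operatorname{Hom}(\mathcal U'_b,\mathcal V'_a)=0$ for $a\le b$.*

By (9), it suffices to consider a map from an object of $\mathcal T_b$ to an object of $\mathcal F_a$, with $b<a+\varepsilon$. Both objects lie in the heart $\mathcal H$ with $\theta_0=b$. Suppose the image $I$ is nonzero. Then $I\in\mathcal Q(b,a+\varepsilon]$, so $Z'(I)$ has a phase $\psi\in(b-\varepsilon,a+\varepsilon]$. Step 2 gives $d_b(I)>0$ and $d_a(I)\le0$. This says $b<\psi\le a$, a contradiction.

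By (9), $\mathcal U'_\theta[1]\subset\mathcal U'_\theta$ and $\mathcal V'_\theta[-1]\subset\mathcal V'_\theta$. So Steps 1 and 3 show that the pairs $(\mathcal U'_\theta,\mathcal V'_\theta)$ form a nested family of bounded t-structures. Step 2, with (8) and (9), gives:

> $(**)$ If $0<b-a\le\varepsilon$ and $0\ne E\in\mathcal U'_a\cap\mathcal V'_b$, then $Z'(E)\in\mathbb R_{>0}\,e^{i\pi\psi}$ for some $\psi\in(a,b]$.

*Step 4: the slicing.*

Put
$$\mathcal P'(\theta)=\mathcal V'_\theta\cap\bigcap_{a<\theta}\mathcal U'_a.$$
The shift axiom is clear, and the Hom-vanishing axiom is Step 3. Compatibility with $Z'$ follows from $(**)$. The bound on $F(\mathcal P'(\theta))$ follows from (8) and (9).

It remains to construct HN filtrations. By boundedness, it suffices to show that each $E$ as in $(**)$ has an HN filtration with phases in $(a,b]$. We prove this for a fixed $(a,b]$ and all its subintervals, by induction on the fixed function $r_a$. This is legitimate because $r_a$ is positive on the sector of phases $(a,b]$, and only finitely many points of $\mathbb Z[i]$ in that sector have $r_a$ below a given bound.

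Suppose both truncations of $E$ at some $t$ inside the interval are nonzero. Each has smaller $r_a$, so we apply induction and concatenate the two filtrations.

Otherwise, for each such $t$, either $E\in\mathcal U'_t$ or $E\in\mathcal V'_t$. Let $\psi$ be the phase of $Z'(E)$. By $(**)$, the first case forces $t<\psi$ and the second forces $t\ge\psi$. Hence $E\in\mathcal P'(\psi)$. ∎

### 5.4 End of the proof

Let $\tau=(Z',\mathcal P')$. For $\tau$-semistable $E$, Proposition 5.3 gives
$$m_\sigma(FE)\le|Z'(E)|/\cos(\pi\varepsilon).\tag{10}$$
So $\tau$ has the support property for the class map $E\mapsto[FE]\in K_0(\mathbb P^N)$. This class is equivalent to the Hilbert polynomial of $FE$, which is the modified Hilbert polynomial of $E$.

We claim that for every perfect complex $A$ on $\mathcal X$ there is a constant $c_A$ with
$$\sum_n\hom(A,E[n])\le c_A|Z'(E)|\quad\text{for all $\tau$-semistable }E.\tag{11}$$
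The objects $A$ with this property form a thick subcategory.

This subcategory contains every $GB$. Indeed, by Lemma 2.1, the number of degrees $n$ with $\operatorname{Hom}(B,B'[n])\ne0$ is bounded uniformly over $\sigma$-semistable $B'$. Apply the mass–Hom bound for $\sigma$ to the HN factors of $FE$. This bounds $\sum_n\hom(B,FE[n])$ by a constant times $m_\sigma(FE)$. Now use adjunction and (10).

Let $A$ be perfect, and form the objects $A_n$ as in the proof of Lemma 5.1. A projective stack has finite cohomological dimension, so $\operatorname{Hom}(A,A_n)=0$ for $n\gg0$. Then $A$ is a summand of the fibre of $A\to A_n$, which is an iterated extension of the objects $GFA_j$. This proves (11). Summing over HN factors gives the mass–Hom bound for $\tau$, and part 1 follows.

Now let $\mathcal X$ be smooth over $\mathbb C$. By the main theorem of [BLS], $D^b(\mathcal X)$ is an admissible subcategory of the derived category of a smooth projective variety, compatibly with dg enhancements. In particular $K_{\rm num}(\mathcal X)$ has finite rank, and a sum of finitely many functions $|\chi(A_j,-)|$ defines a norm on it. So (11) gives the full support property, as in [Ch].

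Masses of stability conditions in one connected component agree up to a bounded factor [Br, §8]. Hence the whole component of $\tau$ has mass–Hom bounds. Part 2 now follows from (Q1) and Theorem A(a). ∎
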